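\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\sa}{\mathrm{sa}}\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\Her}{\operatorname{Her}}
\newcommand{\Cu}{\operatorname{Cu}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\ctr}{\operatorname{ctr}}
\title[Generic single generation]{A generic single generation theorem for $C^*$-algebras of real rank zero and simple $C^*$-algebras of stable rank one}
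\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $A$ be a separable $C^*$-algebra whose quasitraces are traces, for instance an exact one. We show that if $A$ has real rank zero, or is simple and has stable rank one, then the elements that generate $A$ form a dense $G_\delta$ set. No comparison hypothesis and no unit are needed.
\end{abstract}
\maketitle

\section{Introduction}
The generator problem for $\mathrm{II}_1$ factors was recently settled by OpenAI \cite{SG}, and theorems for $C^*$-algebras soon followed. Ma \cite[Theorem 1.3]{Ma} proved single generation for separable simple unital algebras with traces, comparison, and complemented partitions of unity (CPoU). The strongest results we know of are due to Elliott, Li, and Niu. Here \emph{strict comparison} means that $a\precsim b$ whenever $a,b\in(A\otimes\mathcal K)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau$ in the tracial state space $T(A)$.

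\begin{theorem}[{\cite[Theorem 1.2, Corollary 1.4, Theorem 1.5]{ELN}}]\label{thm:ELN}
Let $A$ be separable and unital.
\begin{enumerate}
\item Suppose that $T(A)\ne\varnothing$ and $A$ has strict comparison. If $A$ is simple, or contains the Jiang--Su algebra $\mathcal Z$ unitally, then $A$ is singly generated.
\item If $A$ is pure, has real rank zero and stable rank one, and its quasitraces are traces, then the generators of $A$ form a dense $G_\delta$ set.
\end{enumerate}
\end{theorem}

Some hypothesis is needed, since the same authors found a simple unital AH algebra with no single generator \cite{ELN1}. That algebra has neither stable rank one nor real rank zero, which led them to ask the following.

\begin{Question}[{\cite[Section 1 and the final remark]{ELN1}}]\label{q}
Must a separable $C^*$-algebra be singly generated if it has real rank zero? Must it be if it is simple and has stable rank one?
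\end{Question}

Without strict comparison, positive answers were known for particular constructions, such as diagonal AH algebras \cite{LNR} and certain crossed products \cite{BCC,ELN2}. Earlier results on single or generic generation for regular algebras include \cite{TW,Th1,Th2}.

We answer both parts of Question \ref{q}, in generic form, under the condition
\begin{equation}\tag{Q}\label{Q}
\text{every lower semicontinuous $[0,\infty]$-valued $2$-quasitrace on $A$ is a trace.}
\end{equation}

\begin{theorem}\label{thm:main}
Let $A$ be a separable $C^*$-algebra satisfying \eqref{Q}. Suppose that either
\begin{enumerate}
\item $A$ has real rank zero, or
\item $A$ is simple and has stable rank one.
\end{enumerate}
Then $\{x\in A:C^*(x)=A\}$ is a dense $G_\delta$ subset of $A$.
\end{theorem}

Exact algebras satisfy \eqref{Q} by Haagerup's theorem \cite{H}; see \cite[Remark 2.29]{BK} for unbounded quasitraces.

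\begin{corollary}
Both parts of Question \ref{q} have a positive answer for exact $C^*$-algebras.
\end{corollary}

Part (1) of Theorem \ref{thm:main} removes pureness, stable rank one, and the unit from Theorem \ref{thm:ELN}(2). Part (2) applies, for example, to the crossed product of every free minimal $\Z^d$-action on a compact metrizable space \cite{LN}, where strict comparison can fail. It also strengthens Ma's theorem and the simple case of Theorem \ref{thm:ELN}(1).

\begin{corollary}\label{cor:comparison}
Let $A$ be separable, simple, and unital, with $T(A)\neq\varnothing$ and strict comparison. Then a generic element generates $A$. In particular this holds for separable tracial selfless algebras \cite{R2}, such as $C^*_r(\mathbb F_n)$ for $n\geq2$ \cite{AGEP}.
\end{corollary}

We do not know whether \eqref{Q} can be dropped, and our theorem does not cover the nonsimple case of Theorem \ref{thm:ELN}(1). The results of \cite{SG} and Theorem \ref{thm:ELN} are not assumed, but several ideas come from those papers. They are identified where they are used.

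\subsection*{Outline of the paper:}
As in \cite{ELN}, we first obtain a universal bound on the number of generators and then lower it by a matrix argument. Section \ref{sec:traces} shows that in real rank zero eight self-adjoint elements approximately generate any finite set, uniformly over traces. Section \ref{sec:norm} absorbs the tracially small error. Comparison is replaced there by an inequality of the form $K[a]\le K[b]$, at a cost independent of $K$. Section \ref{sec:sr1} shows that a simple algebra of stable rank one has real rank zero modulo Cuntz-small elements, so that the same results apply. Section \ref{sec:final} produces the generic generator.

\section{Approximation in traces for real rank zero}\label{sec:traces}
We write $\Her(a)=\overline{aAa}$, $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$, and $\|x\|_{2,T(A)}=\sup_{\tau\in T(A)}\|x\|_{2,\tau}$, with $\sup\varnothing=0$. The notation $F\subset_\eps B$ means that $\dist(y,B)<\eps$ for all $y\in F$. Generated subalgebras need not contain a unit. A finite-dimensional algebra is generated by two self-adjoint elements, and by one if it is commutative.

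Real rank zero passes to hereditary subalgebras, quotients, matrix algebras, and products \cite{BP}. A finite subset of an algebra $Q$ of real rank zero lies in a separable subalgebra of real rank zero. We also use four standard facts about such a $Q$.
\begin{enumerate}
\item[(R1)] Given a projection $p$, a finite set $F$, and $\eta>0$, there are a partition $p=\sum_ip_i$ into projections and scalars $\lambda_i(x)$ with $\|p_ixp_i-\lambda_i(x)p_i\|<\eta$ for $x\in F$. (Approximately diagonalize the compressed real and imaginary parts one after another.)
\item[(R2)] For projections $p,q$, each $y\in qQp$ is a limit of sums $\sum_k\mu_ku_k$, where $\mu_k>0$ and the $u_k\in qQp$ are partial isometries with orthogonal sources and orthogonal ranges. (If $e\in\Her(y^*y)$ is a projection, then $ye$ has a polar decomposition in $Q$.)
\item[(R3)] If $\sum_i[p_i]=\sum_j[q_j]$ in the Murray--von Neumann semigroup, there are partitions $p_i=\sum_jp_{ij}$ and $q_j=\sum_iq_{ij}$ with $p_{ij}\sim q_{ij}$ \cite{Z,AP}. Consequently, finitely many decompositions of one class $[p]$ can be realized by mutually commuting partitions of $p$.
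\item[(R4)] Finite-dimensional subalgebras of quotients of $Q$ lift to $Q$, not necessarily unitally; see \cite[Section 3]{BP} and \cite[Lemma 9.8]{E}.
\end{enumerate}

The first lemma is a variant of the weak divisibility results of Perera and R{\o}rdam \cite[Section 5]{PR}.

\begin{lemma}\label{lem:split}
Let $Q$ be unital of real rank zero, $F\subset Q$ finite, $\eps>0$, and $n\in\N$. There are a projection $e$, possibly zero, and a finite-dimensional subalgebra $E_0\subset(1-e)Q(1-e)$ such that $\dist(y-eye,E_0)<\eps$ for $y\in F$, and such that $eQe$ has a unital finite-dimensional subalgebra whose simple summands all have size at least $n$.
\end{lemma}
\begin{proof}
We may assume that $Q$ is separable. Let $\mathcal G$ be the set of projections $g\in Q$ with $n[g]\le[1]$, and let $I_g$ be the closed ideal generated by $g$.

These ideals are upward directed. Given $g,g'\in\mathcal G$, write $[1]=n[g]+[r]$. Since $n[g']\le n[g]+[r]$, (R3) gives commuting projections $p_1,\dots,p_n\le g'$ with $\sum_i[p_i]\le[r]$ and $[g'-p_i]\le n[g]$. Their product $p$ satisfies $n([g]+[p])\le[1]$ and $g'-p\in I_g$. A projection of class $[g]+[p]$ thus lies in $\mathcal G$ and generates an ideal containing $g$ and $g'$.

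Let $I$ be the closure of $\bigcup_gI_g$. If $\pi$ is an irreducible representation of dimension at least $n$, Glimm's lemma gives $a\in Q_+$ with $\pi(a)\ne0$ and $n[a]\le[1]$ in $\Cu(Q)$. Some projection of $\Her(a)$ is not killed by $\pi$, so $\pi(I)\neq0$. Hence $Q/I$ is of type I. A separable type I algebra of real rank zero is AF \cite{L1}. By (R4), there are a unital finite-dimensional $E_1\subset Q$ and $g\in\mathcal G$ with $F\subset_{\eps/3}E_1+I_g$.

Choose a minimal projection $f$ in each summand of $E_1$ and an approximate unit of projections in $fI_gf$. Transporting these by matrix units gives an approximate unit of projections for $I_g$ that commutes with $E_1$. A sufficiently late member $e$ satisfies $n[g]\le[e]$ and the first assertion, with $E_0=(1-e)E_1$.

Write $[e]=n[g]+[r']$. Since $r'\in I_g$, (R3) expresses $[r']$ as a sum of classes of commuting subprojections of $g$. Let $g=\sum_\alpha g_\alpha$ be the partition they generate. Then $[e]=\sum_\alpha n_\alpha[g_\alpha]$ with all $n_\alpha\ge n$, which is the second assertion.
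\end{proof}

\begin{lemma}\label{lem:compare}
Let $Q$ be separable and unital of real rank zero. Let $p,q\in M_k(Q)$ be projections with $\tau(p)\le\tau(q)$ for all $\tau\in T(Q)$. For every $\eta>0$ there is a projection $p'\le p$ with $p'\precsim q$ and $\tau(p-p')<\eta$ for all $\tau\in T(Q)$.
\end{lemma}
\begin{proof}
Let $(x_j)$ be a dense sequence in $M_k(Q)$ in which every term recurs infinitely often. Put $p_0=p$ and $q_0=q$. Apply (R2) to $q_{j-1}x_jp_{j-1}$ and remove the sources and ranges that occur. This gives $p_j\le p_{j-1}$ and $q_j\le q_{j-1}$ with $p-p_j\sim q-q_j$ and $\|q_jx_jp_j\|<1/j$.

Fix $\tau$. In $M=\pi_\tau(M_k(Q))''$, the strong limits satisfy $q_\infty Mp_\infty=0$. So the central support $z$ of $p_\infty$ is orthogonal to $q_\infty$. The trace $\tau(z\,\cdot)$ agrees on $p-p_\infty$ and $q-q_\infty$, and $\tau(zp)\le\tau(zq)$ by hypothesis. Hence $\tau(p_\infty)\le\tau(zq_\infty)=0$. By Dini's theorem, $\tau(p_j)\to0$ uniformly on $T(Q)$. Take $p'=p-p_j$ with $j$ large.
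\end{proof}

For the next four lemmas, fix separable unital algebras $Q_n$ of real rank zero with $T(Q_n)\ne\varnothing$. Assume that $Q_n$ has a unital finite-dimensional subalgebra whose summands have size at least $n$. For a free ultrafilter $\omega$, put
\[
N=\prod_nQ_n\Big/\{(x_n):\lim_\omega\|x_n\|_{2,T(Q_n)}=0\}.
\]
This algebra has real rank zero. A projection $p\in N$ has \emph{size} $s$ if $\tau(p)=s$ for all $\tau\in T(N)$. For results on tracial ultrapowers related to the next lemma, see \cite{EHSS,V}.

\begin{lemma}\label{lem:ultra}
\begin{enumerate}
\item For each $m$, every projection in $N$ is a sum of $m$ equivalent projections.
\item For $x=[(x_n)]\in N$, one has $\sup_{\tau\in T(N)}|\tau(x)|=\lim_\omega\sup_{\tau\in T(Q_n)}|\tau(x_n)|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Lift the projection to projections $p_n\in Q_n$. In $Q_n$, write $[1]=\sum_\alpha n_\alpha[g_\alpha]$ with $n_\alpha\ge n$. By (R3), after subdividing the $g_\alpha$ we have $[p_n]=\sum_\alpha k_\alpha[g_\alpha]$. Divide each $k_\alpha$ by $m$ with remainder. This gives $[p_n]=m[p_n']+[r_n]$ with $\tau(r_n)\le m/n$ for all $\tau\in T(Q_n)$.

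(2) Limit traces give one inequality. For the other, it suffices to treat self-adjoint $x$, without absolute values. After adding a scalar, approximating in norm, and rescaling, we are reduced to the following claim. If $x=\sum_ik_ip_i$, with projections $p_i$ and integers $k_i\ge0$, and $\lim_\omega\sup_\tau\tau(x_n)<m\in\N$, then $\tau(x)\le m$ for all $\tau\in T(N)$.

Lift the $p_i$ to projections and apply Lemma \ref{lem:compare} in $Q_n$ with $\eta=1/n$, for $\omega$-most $n$. This gives $\sum_ik_i[p_i]\le m[1]$ over $N$, and the claim follows.
\end{proof}

By (2), both algebraic relations and bounds on $\sup_{T(N)}|\tau(\cdot)|$ can be tested on representing sequences. If every finite part of a countable system of such conditions on finitely many contractions is approximately solvable in $N$, then the whole system is solvable \cite[Lemma 3.1]{KR}. We call this the \emph{diagonal argument}.

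The next two lemmas adapt Popa's local quantization and incremental patching \cite{P}, so that they hold for all traces at once.

\begin{lemma}\label{lem:compress}
Let $q\in N$ have size $s>0$, and let $F_0\subset F\subset qNq$ be finite. Suppose that $|\tau(x)|\le\Delta$ for $x\in F_0$ and $\tau\in T(N)$. For every $\eta>0$ there are a projection $p\le q$ of some size $\kappa>0$ and a finite-dimensional commutative algebra $C$ with unit $p$ such that $pFp\subset_\eta C$ and
\[
\|pxp\|_{2,T(N)}\le\sqrt\kappa\,\bigl(|F_0|^{1/2}\Delta/s+\eta\bigr)\qquad(x\in F_0).
\]
\end{lemma}
\begin{proof}
Let $\Phi$ range over the convex combinations of inner automorphisms of $qNq$. Fix $\tau$, and let $\ctr$ be the center-valued trace of $\pi_\tau(N)''$. Composing $\ctr$ with characters of the center gives tracial states on $N$. Hence $\ctr(q)=s$, and $\|\ctr(x)\|\le\Delta$ for $x\in F_0$. Dixmier's averaging theorem in the corner cut by $q$, together with Kaplansky density, gives
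\[
\inf_\Phi\sum_{x\in F_0}\|\Phi(x)\|_{2,\tau}^2\le|F_0|\Delta^2/s.
\]
The sum is convex in $\Phi$, and affine and continuous in $\tau$. By the minimax theorem, a single map $\Phi(x)=\sum_{k=1}^Kb_k^*xb_k$, with $b_k\in qNq$ and $\Phi(q)=q$, satisfies
\begin{equation}\label{eq:dixmier}
\|\Phi(x)\|_{2,T(N)}\le\sqrt s\,\bigl(|F_0|^{1/2}\Delta/s+\eta/2\bigr)\qquad(x\in F_0).
\end{equation}

Apply (R1) to $q$ and $F'=\{b_k^*xb_l:x\in F\cup\{q\},\ k,l\le K\}$ with a tolerance $\beta$. We obtain $q=\sum_iq_i$ and scalars $\lambda_i(y)$. We claim that there are $m$ and projections $p_i\le q_i$ with
\[
[q_i]=2^m[p_i],\qquad\Bigl\|\sum_{i\ne j}p_iyp_j\Bigr\|<\beta\quad(y\in F').
\]
For one triple $(y,i,j)$ with $i\neq j$, approximate $q_iyq_j$ by $y'=\sum_k\mu_ku_k$ as in (R2). Split each $u_k^*u_k$ into equivalent halves $r_k$ and $r_k'$. Replace $q_j$ by the sum of the $r_k$ and half of $q_j-\sum_ku_k^*u_k$. Replace $q_i$ by the sum of the $u_kr_k'u_k^*$ and half of $q_i-\sum_ku_ku_k^*$. Halve the other projections arbitrarily. The new $(i,j)$ corner of $y'$ is zero. Repeating this for every triple, with sufficiently small errors, proves the claim.

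Choose matrix units $(f^i_{kl})_{k,l\le K}$ with $\sum_kf^i_{kk}=p_i$. Put $u_0=\sum_{i,k}b_kf^i_{k1}$ and $\mu_i(x)=\sum_k\lambda_i(b_k^*xb_k)$. For $x\in F\cup\{q\}$,
\[
\Bigl\|u_0^*xu_0-\sum_i\mu_i(x)f^i_{11}\Bigr\|\le2K^2\beta,\qquad
\|q_i\Phi(x)q_i-\mu_i(x)q_i\|\le K\beta.
\]
Write $o(1)$ for quantities that tend to zero with $\beta$, for fixed $K$ and $F$. Taking $x=q$ shows that $u_0^*u_0$ is within $o(1)$ of $\sum_if^i_{11}$. So $u_0$ is within $o(1)$ of its polar part $u\in qN$, which has source $\sum_if^i_{11}$.

Let $p=uu^*$, and let $C$ be spanned by the $uf^i_{11}u^*$. Then $p$ has size $\kappa=s/(2^mK)$, and $\dist(pxp,C)=o(1)$. Since $\tau(f^i_{11})=(\kappa/s)\tau(q_i)$,
\[
\|pxp\|_{2,\tau}\le\sqrt{\kappa/s}\,\Bigl\|\sum_i\mu_i(x)q_i\Bigr\|_{2,\tau}+o(1)\sqrt\kappa
\le\sqrt{\kappa/s}\,\|\Phi(x)\|_{2,\tau}+o(1)\sqrt\kappa .
\]
Now use \eqref{eq:dixmier} and take $\beta$ small.
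\end{proof}

In place of freeness we use the following condition, which is linear in the trace.

\begin{lemma}\label{lem:graded}
Let $G$ be a finite group, $S\subset N$ a separable $C^*$-subalgebra, and $f\in N$ a projection of size $t_0>0$. There is a homomorphism $w:G\to U(fNf)$ such that
\[
\tau(w_{g_1}s_1\cdots w_{g_l}s_l)=0\qquad(\tau\in T(N),\ s_i\in S,\ g_1\cdots g_l\ne1).
\]
\end{lemma}
\begin{proof}
Fix a finite set $S_0\subset S$ of contractions, $r\in\N$, $\theta\in(0,t_0)$, and $\delta>0$. A \emph{partial representation of size $t$} is a homomorphism $w$ from $G$ to the unitary group of a corner whose unit $w_1\le f$ has size $t$. Its \emph{letters} are the $w_g$, of degree $g$, and $q=f-w_1$, of degree $1$. A \emph{word} is a formal product $a_1s_1\cdots a_ls_l$ with $1\le l\le r$, letters $a_i$, and $s_i\in S_0$. Its degree is the product of the degrees of its letters.

Let $R$ be the number of words, and put $\Lambda=2^rR^{1/2}/\theta$. Let $\Delta(w)$ be the supremum of $|\tau(x)|$ over $\tau\in T(N)$ and words $x$ of degree other than $1$. Consider the set of $t\in[0,t_0]$ for which some partial representation of size $t$ satisfies
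\begin{equation}\label{eq:growth}
\Delta(w)+\delta\le\delta e^{\Lambda t}.
\end{equation}
It contains $0$ and is closed by the diagonal argument. Let $t$ be its maximum, attained by $w$. We claim that $t>t_0-\theta$.

Suppose not, so that $q$ has size at least $\theta$. Let $F$ consist of the elements $xq$, where $x$ is a word beginning with $q$. Let $F_0$ consist of those that come from a word of degree other than $1$. Choose $\eta>0$ with $(1+\eta)^r\le1+\delta$, and let $p,\kappa,C$ be given by Lemma \ref{lem:compress}. By Lemma \ref{lem:ultra}(1), we can place the regular representation of $G$ unitally under each minimal projection of $C$. The sum is a homomorphism $v:G\to U(pNp\cap C')$ with $\tau(v_gc)=0$ for $g\ne1$ and $c\in C$.

Put $w'_g=w_g+v_g$, a partial representation of size $t+\kappa$. Each letter of degree $g$ changes by $\pm v_g$. So the trace of a word of degree $g\ne1$ changes by fewer than $2^r$ terms, each of which has, after a cyclic rotation, the form
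\[
\pm\tau(v_{h_1}x_1\cdots v_{h_m}x_m),\qquad 1\le m\le r,\quad x_i\in F.
\]
Here $h_1\deg(x_1)\cdots h_m\deg(x_m)$ is conjugate to $g$.

If some $x_i$ has degree other than $1$, the Cauchy--Schwarz inequality bounds the term by
\[
\sqrt\kappa\,\|px_ip\|_{2,\tau}\le\kappa\bigl(R^{1/2}\Delta(w)/\theta+\delta\bigr).
\]
Otherwise $h_1\cdots h_m\ne1$. Replacing each $px_ip$ by an element of $C$ within $\eta$ then makes the term zero, so the term is at most $\kappa\delta$ in modulus. It follows that
\[
\Delta(w')+\delta\le(1+\Lambda\kappa)(\Delta(w)+\delta)\le\delta e^{\Lambda(t+\kappa)}.
\]
This contradicts maximality and proves the claim.

Thus $f-w_1$ has size less than $\theta$, and $\Delta(w)\le\delta e^\Lambda$ by \eqref{eq:growth}. Since $\Lambda$ does not depend on $\delta$, both quantities can be made arbitrarily small for any $S_0$ and $r$. Apply the diagonal argument with a countable dense subset of the unit ball of $S$.
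\end{proof}

The perturbation in the next proof is the one introduced in \cite[Section 3]{SG} and also used in \cite{ELN}. We estimate its effect by telescoping, for which Lemma \ref{lem:graded} suffices.

\begin{lemma}\label{lem:perturb}
Let $P\subset N$ be a unital copy of $M_m$, and let $f\in P$ be a minimal projection. Let $u\in N$ be a unitary, $y\in N$ a self-adjoint contraction, and $\eta>0$. There are a finite-dimensional $E\subset fNf$, a unitary $u'$ with $\|u'-u\|_{2,T(N)}<\eta$, and a unitary $W'\in C^*(P,E,u')$ such that
\[
\re\tau(W'y)\ge\tfrac1{12}\tau(y^2)\qquad(\tau\in T(N)).
\]
\end{lemma}
\begin{proof}
Take $n>\eta^{-2}$. Let $H=(\Z/3)^n$, with basis $\gamma_1,\dots,\gamma_n$, and let $G=(\bigoplus_H\Z/3)\rtimes H$ be the wreath product. Write $\delta_\gamma$ for the generator of the copy of $\Z/3$ at $\gamma\in H$, so that $\gamma\delta_0\gamma^{-1}=\delta_\gamma$. The elements $\gamma_k-\gamma_j$ with $j\ne k$ are distinct and nonzero.

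Apply Lemma \ref{lem:graded} with $S=C^*(P,u,y)$, and put $E=C^*(w(G))$. Choose matrix units for $P$ with $e_{11}=f$, and define unitaries $\tilde w_g=\sum_ie_{i1}w_ge_{1i}$. Let $N_g$ be the closed span of the products $s_0\tilde w_{g_1}s_1\cdots\tilde w_{g_l}s_l$ with $s_i\in S$ and $g_1\cdots g_l=g$. Then
\begin{equation}\label{eq:grading}
S\subset N_1,\qquad N_gN_h\subset N_{gh},\qquad N_g^*=N_{g^{-1}},\qquad\tau(N_g)=0\quad(g\ne1).
\end{equation}
Choose $g_1,\dots,g_{n+1}\in G$ with $g_1\cdots g_k=\gamma_k$ for $k\le n$ and $g_1\cdots g_{n+1}=\delta_0$. Define
\[
V_k=\tilde w_{g_1}u\cdots\tilde w_{g_k}u,\quad W=V_n\tilde w_{g_{n+1}},\quad x=Wy,\quad
z=\tfrac i6(x-x^*),\quad h=\frac1n\sum_{j=1}^nV_j^*zV_j .
\]
Then $x\in N_{\delta_0}$ and $V_j^*xV_j\in N_{\delta_{-\gamma_j}}$. By \eqref{eq:grading}, every $\tau\in T(N)$ satisfies
\[
\tau(x)=0,\qquad\tau(izx)=\tfrac16\tau(y^2),\qquad\tau(z^2)=\tfrac1{18}\tau(y^2),\qquad\tau(h^2)=\tfrac1n\tau(z^2).
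\]
Put $u'=ue^{ih}$, so that $\|u'-u\|_{2,T(N)}\le n^{-1/2}<\eta$. Let $W'$ be the product $W$ with every $u$ replaced by $u'$. Set $h_k=V_khV_k^*$ and $U_k=e^{ih_1}\cdots e^{ih_k}$, with $U_0=1$. Then $W'=U_nW$.

Let $\alpha_k=\tau(U_ke^{i(n-k)z/n}x)$. Then $\alpha_n=\tau(W'y)$, and
\[
\alpha_k-\alpha_{k-1}=\tau\bigl((e^{ih_k}-e^{iz/n})X_k\bigr),\qquad X_k=e^{i(n-k)z/n}xU_{k-1}.
\]
The contraction $X_k$ lies in the closed span of the $N_g$ with $g$ in the subgroup generated by $\delta_0$ and the $\delta_{\gamma_l-\gamma_j}$ with $l<k$. On the other hand, $h_k-z/n$ is a sum of terms of degrees $\delta_{\gamma_k-\gamma_j}^{\pm1}$ with $j\ne k$. None of these degrees lies in that subgroup, so $\tau((h_k-z/n)X_k)=0$. Since $|e^{it}-1-it|\le t^2/2$,
\[
|\alpha_k-\alpha_{k-1}|\le\tfrac12\tau(h^2)+\tfrac1{2n^2}\tau(z^2)\le\tfrac1n\tau(z^2),\qquad
|\alpha_0-\tau(izx)|\le\tfrac12\tau(z^2).
\]
Hence $\re\alpha_n\ge\frac16\tau(y^2)-\frac32\tau(z^2)=\frac1{12}\tau(y^2)$.
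\end{proof}

\begin{proposition}\label{prop:tracial}
Let $Q$ be unital of real rank zero, $F\subset Q_\sa$ finite, and $\eps>0$. There is a subalgebra $B$, generated by eight self-adjoint elements, such that each $y\in F$ satisfies $\|y-b\|_{2,T(Q)}<\eps$ for some $b\in B_\sa$.
\end{proposition}
\begin{proof}
We may assume that $F$ consists of contractions. We first prove the statement for $N$, with six generators. For a unital subalgebra $B\subset N$, put $\rho(y,B)=\inf_{b\in B}\|y-b\|^2_{2,T(N)}$. The infimum can be taken over self-adjoint contractions, because taking real parts and applying a real $1$-Lipschitz function do not increase $2$-distances.

Fix $\gamma,\beta\in(0,1)$ and $l\in\N$, and put $m=l|F|$. Choose a unital copy $P$ of $M_m$ in $N$, with diagonal matrix units $f_1,\dots,f_m$. List $F$ as $y_1,\dots,y_m$, each element occurring $l$ times. Starting from $u_0=1$, we construct algebras
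\[
B_j=C^*(P,E_1,\dots,E_j,u_j),
\]
where $E_j\subset f_jNf_j$ is finite-dimensional and $u_j$ is unitary.

At step $j$, choose a self-adjoint contraction $b\in B_{j-1}$ that nearly attains $\rho(y_j,B_{j-1})$. Apply Lemma \ref{lem:perturb} to $f_j$, $u_{j-1}$, and $(y_j-b)/2$, obtaining $E_j$, $u_j$, and $W'$. For every $\tau$,
\[
\|y_j-b-\gamma W'\|_{2,\tau}^2\le(1-\gamma/12)\|y_j-b\|_{2,\tau}^2+\gamma^2 .
\]
A fixed $*$-polynomial in a unitary variable, with coefficients in $N$, is $2$-norm continuous. So, if $u_j$ is chosen close enough to $u_{j-1}$,
\[
\rho(y_j,B_j)\le(1-\gamma/12)\rho(y_j,B_{j-1})+\gamma^2+\beta,\qquad
\rho(y,B_j)\le\rho(y,B_{j-1})+\beta\quad(y\in F).
\]
Thus $\rho(y,B_m)\le(1-\gamma/12)^l+12\gamma+m\beta$ for $y\in F$. This is small if $\gamma$, $l$, and $\beta$ are suitably chosen, in that order. Each of $P$, $\bigoplus_jE_j$, and $C^*(u_m)$ has two self-adjoint generators, so $B_m$ has six.

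Now let $Q$ be general; we may assume it is separable. For each $n$, Lemma \ref{lem:split} with tolerance $\eps/2$ gives a projection $e_n$ and an algebra $E_{0,n}$. If some $e_nQe_n$ has no tracial state, every $\tau\in T(Q)$ vanishes on it, and $B=E_{0,n}$ works.

Otherwise form $N$ from $Q_n=e_nQe_n$, and apply the first part to the elements $[(e_nye_n)]$. Lift the six generators and pass to a suitable coordinate $n$. We obtain six self-adjoint elements of $e_nQe_n$ whose polynomials approximate $e_nFe_n$ within $\eps/2$ in $\|\cdot\|_{2,T(Q_n)}$, and hence in $\|\cdot\|_{2,T(Q)}$. Adjoin two generators of $E_{0,n}$.
\end{proof}

\section{Approximation in norm without comparison}\label{sec:norm}
Call $A$ \emph{locally $k$-generated} if, for every finite $F\subset A$ and $\eps>0$, there are $x_1,\dots,x_k\in A_\sa$ with $F\subset_\eps C^*(x_1,\dots,x_k)$.

Lower semicontinuous $2$-quasitraces $\tau$ correspond to functionals $d_\tau$ on $\Cu(A)$ \cite[Section 4]{ERS}. The Cuntz semigroup of a hereditary subalgebra is an ideal of $\Cu(A)$, and a functional on an ideal extends by the value $\infty$. Hence \eqref{Q} passes to hereditary subalgebras. The following two facts hold in every $C^*$-algebra.
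\begin{enumerate}
\item[(C1)] If $a,b\ge0$ and $a\le b+\delta1$, then $(a-\delta)_+\precsim b$.
\item[(C2)] If $a,b\in(A\otimes\mathcal K)_+$ and $2d_\tau(a)\le d_\tau(b)$ for all lower semicontinuous $2$-quasitraces $\tau$, then for each $\delta>0$ there is $K\geq1$ with $K[(a-\delta)_+]\le K[b]$ \cite[Proposition 2.2.6]{R1}.
\end{enumerate}

We have no control over $K$. The next lemma shows that this does not affect the number of generators.

\begin{lemma}\label{lem:witness}
Let $Q$ be unital of real rank zero, and let $e\in Q$ be a projection with $m[e]\le K[1]$. There are a subalgebra $B$, generated by four self-adjoint elements, and $V\in M_{K\times m}(B)$ with $V^*V=e\otimes1_m$.
\end{lemma}
\begin{proof}
By (R3), there are projections $p_{ik}\sim q_{ik}$ in $Q$, for $i\le m$ and $k\le K$, such that $\sum_kp_{ik}=e$ for each $i$ and $\sum_iq_{ik}\le1$ for each $k$. Again by (R3), we may take all $p_{ik}$ in one finite-dimensional commutative algebra $C_1$, and all $q_{ik}$ in another, $C_2$.

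It suffices to enlarge $C_1$ and $C_2$ to algebras of the same kind, and to find $x\in Q$, so that $p_{ik}\sim q_{ik}$ in $B=C^*(C_1,C_2,x)$ for all $i,k$. Indeed, the $(k,i)$ entry of $V$ can then be any partial isometry in $B$ from $p_{ik}$ onto $q_{ik}$.

We start from $x=0$ and treat one pair at a time. Equivalences already obtained survive a small change of $x$: approximate the partial isometry by a polynomial, cut it by the two projections, and take the polar part.

Let $p\in C_1$ and $q\in C_2$ be the next pair, and let $\eta>0$. By (R3), there are a partial isometry $v\in Q$ from $p$ onto $q$ and a partition $p=\sum_jp_j$ such that each $p_j$ lies under a minimal projection of $C_1$, and each $q_j=vp_jv^*$ lies under a minimal projection of $C_2$. Refining by (R1), we may assume that $\|p_jv^*xp_j-\lambda_jp_j\|<\eta$ for nonzero scalars $\lambda_j$. Adjoin the $p_j$ to $C_1$ and the $q_j$ to $C_2$, and put
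\[
x'=x+\sum_j(\lambda_jvp_j-q_jxp_j).
\]
Then $\|x'-x\|<\eta$ and $v=\sum_j\lambda_j^{-1}q_jx'p_j\in C^*(C_1,C_2,x')$.
\end{proof}

\begin{proposition}\label{prop:small}
Let $Q$ be unital of real rank zero, $z\in Q$ a projection, and $r_1,\dots,r_L\in zQz$. Suppose that $2KL[z]\le K[1]$ for some $K\geq1$. For every $\eps>0$, all $r_l$ lie within $\eps$ of a subalgebra generated by eight self-adjoint elements.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:split} in $zQz$ with $n=K$. We obtain $e\le z$, the algebra $E_0$, and a unital subalgebra $E=\bigoplus_\alpha M_{n_\alpha}$ of $eQe$ with $n_\alpha\ge K$. Let $f\in E$ have rank $\lfloor n_\alpha/K\rfloor$ in each summand. Then $K[f]\le[e]\le2K[f]$ in $E$. So there are $t_1,\dots,t_K,s_1,\dots,s_{2K}\in Ef$ with
\[
t_j^*t_k=\delta_{jk}f,\qquad\sum_ks_ks_k^*=e .
\]
Lemma \ref{lem:witness}, with $m=2KL$, gives $B$ and $V$. Let $\xi$ be the column with the $2KL$ entries $er_les_k\in eQf$. Put $\zeta=V\xi\in(Qf)^K$ and $x=\sum_k\zeta_kt_k^*$. Then
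\[
\zeta_k=xt_k,\qquad\xi=V^*\zeta,\qquad er_le=\sum_k(er_les_k)s_k^* .
\]
Hence $C^*(B,E_0\oplus E,x)$ contains $E_0$ and every $er_le$. It has $4+2+2$ self-adjoint generators.
\end{proof}

We will truncate errors as follows. Suppose that $r_1,\dots,r_L\in A_\sa$ satisfy $\|r_l\|_{2,T(A)}<\delta$. Put $r_l'=(r_l-\eps)_+-(-r_l-\eps)_+$ and $z_0=\sum_l|r'_l|$. By Chebyshev's inequality,
\begin{equation}\label{eq:truncate}
\|r_l-r_l'\|\le\eps,\qquad r_l'\in\Her(z_0),\qquad d_\tau(z_0)\le L\delta^2/\eps^2\quad(\tau\in T(A)).
\end{equation}

\begin{corollary}\label{cor:sixteen}
A unital algebra $A$ of real rank zero satisfying \eqref{Q} is locally $16$-generated.
\end{corollary}
\begin{proof}
Let $y_1,\dots,y_L\in A_\sa$ and $\eps>0$, and put $\delta=\eps/(2L)$. By Proposition \ref{prop:tracial}, $y_l=b_l+r_l$, where $\|r_l\|_{2,T(A)}<\delta$ and the $b_l$ are self-adjoint elements of a subalgebra with eight self-adjoint generators. Take $r_l'$ and $z_0$ as in \eqref{eq:truncate}. Choose a projection $z\in\Her(z_0)$ with $\|zr_l'z-r_l'\|<\eps$.

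Every lower semicontinuous $2$-quasitrace satisfies $4L\,d_\tau(z)\le d_\tau(1)$. This is trivial if $d_\tau(1)=\infty$, and otherwise follows from \eqref{Q} and \eqref{eq:truncate}. By (C2), $2KL[z]\le K[1]$ for some $K$. Applying Proposition \ref{prop:small} to the $zr_l'z$ gives eight more generators, and the total error is less than $3\eps$.
\end{proof}

\section{Small boundaries in stable rank one}\label{sec:sr1}
In this section $A$ is separable, simple, non-elementary, and of stable rank one. These properties pass to nonzero hereditary subalgebras. Given nonzero $a_1,\dots,a_k\in A_+$ and $m\in\N$, simplicity and Glimm's lemma provide a nonzero $g\in A_+$ with $m[g]\le[a_i]$ for all $i$. We use the following results.
\begin{enumerate}
\item[(S1)] If $a\precsim b$, then $a=x^*x$ for some $x$ with $xx^*\in\Her(b)$ \cite[Proposition 2.5]{CES}. So $\Her(a)$ embeds in $\Her(b)$, preserving Cuntz classes.
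\item[(S2)] If $a\precsim b$ in an algebra $D$ of stable rank one and $\eps>0$, then $u(a-\eps)_+u^*\in\Her(b)$ for some unitary $u\in\widetilde D$ \cite[Proposition 2.4]{Ro}.
\item[(S3)] Infima of pairs exist in $\Cu(A)$, and $(x\wedge y)+z=(x+z)\wedge(y+z)$ \cite[Theorem 3.8]{APRT}.
\item[(S4)] If $u\ll w\le x$ in $\Cu(A)$, there is $c$ with $u+c\le x\le w+c$ \cite[Lemma 7.1]{RW}.
\end{enumerate}

\begin{lemma}\label{lem:tower}
If $x'\ll x\le ky$ in $\Cu(A)$, there are $y\ge w_1\gg w_2\gg\dots\gg w_k$ with
\[
x'\le w_1+\dots+w_k,\qquad w_2+\dots+w_k\le x .
\]
\end{lemma}
\begin{proof}
For $k=1$, take $w_1=y$. For $k>1$, put $w_1=x\wedge y$. By (S3),
\[
kw_1=\bigwedge_{j=0}^k\bigl(jx+(k-j)y\bigr)\ge x .
\]
Choose $x''$ with $x'\ll x''\ll x$, and then $u\ll w_1$ with $x''\le ku$. By (S4), there is $c$ with $u+c\le x\le w_1+c$. Put $x_1=c\wedge(k-1)u$. Since $x''\le w_1+c$ and $x''\le w_1+(k-1)u$, (S3) gives $x''\le w_1+x_1$. Hence $x'\le w_1+x_1'$ for some $x_1'\ll x_1$.

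The induction hypothesis for $x_1'\ll x_1\le(k-1)u$ gives $u\ge w_2\gg\dots\gg w_k$ with $x_1'\le w_2+\dots+w_k$ and $w_3+\dots+w_k\le c$. Then $w_2\ll w_1$, and $w_2+\dots+w_k\le u+c\le x$.
\end{proof}

Fu \cite{F} proved that stable rank one gives real rank zero modulo tracially small elements. We need the smallness to hold in the Cuntz order.

\begin{proposition}\label{prop:boundary}
Let $a\in A_+$, $\eps>0$, and $0\ne g\in A_+$. There is a positive contraction $e\in\Her(a)$ with $e(a-2\eps)_+=(a-2\eps)_+$ and $e-e^2\precsim g$.
\end{proposition}
\begin{proof}
If $\sigma(a)$ omits a point of $(0,\eps)$, take a spectral projection. Otherwise choose a nonzero positive function of $a$ supported in $(0,\eps/3)$, and shrink $g$ to be Cuntz below it. Then $x=[(a-\eps/3)_+]$ satisfies $x+[g]\le[a]$. By simplicity, $x\le k[g]$ for some $k$. Lemma \ref{lem:tower}, with $x'=[(a-\eps/2)_+]$, gives $[g]\ge w_1\gg\dots\gg w_k$ with
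\[
[(a-\eps)_+]\ll w_1+\dots+w_k\le[a].
\]
Choose $w_j'\ll w_j$ with $[(a-\eps)_+]\le\sum_jw_j'$, and with $w_{j+1}\le w_j'$ for $j<k$.

Put $d_0=g$. Recursively, use (S1) to choose $b_j\in\Her(d_{j-1})_+$ of class $w_j$. Then choose positive contractions $c_j,d_j\in C^*(b_j)$ with $c_jd_j=d_j$ and $w_j'\le[d_j]$. For $l>j$ we have $c_jc_l=c_l$. So the elements $c_j-c_j^2$ of $\Her(g)$ are pairwise orthogonal. Therefore $c=\bigoplus_jc_j$ and $d=\bigoplus_{j\geq1}d_j$ satisfy
\[
cd=d,\qquad c-c^2\precsim g,\qquad(a-\eps)_+\precsim d,\qquad c\precsim a .
\]
By (S1), we may regard $c$ and $d$ as elements of $D=\Her(a)$. By (S2), there is a unitary $u\in\widetilde D$ with $u(a-2\eps)_+u^*\in\Her(d)$. Take $e=u^*cu$.
\end{proof}

We now use the Cuntz-null sequences of Fu and Lin \cite{FL}. Let $J_0\subset\ell^\infty(A)$ consist of the $(x_n)$ such that, for every nonzero $g\in A_+$, one has $x_n^*x_n\precsim g$ for all large $n$. This is a self-adjoint two-sided ideal, since every nonzero $[g]$ dominates some nonzero $2[g']$. Put
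\[
Q_A=\ell^\infty(A)/\overline{J_0},
\]
and map $A$ to $Q_A$ by constant sequences. The definition of the quotient norm gives:
\begin{enumerate}
\item[(L)] Suppose that a bounded self-adjoint sequence $(x_n)$ has norm less than $\eps$ in $Q_A$, and let $0\ne g\in A_+$. For all large $n$ there is $t\in A_\sa$ with $\|x_n-t\|<\eps$ and $|t|\precsim g$.
\end{enumerate}
Fix nonzero $g_n\in A_+$ that are eventually Cuntz below each nonzero positive element. To obtain them, take a dense sequence $(a_k)$ of positive elements of norm one, and require $g_n\precsim(a_k-\frac12)_+$ for $k\le n$.

\begin{corollary}\label{cor:rrzero}
The algebra $Q_A$ has real rank zero.
\end{corollary}
\begin{proof}
Let $a=[(a_n)]$ with $a_n\ge0$, and let $\eps>0$. Proposition \ref{prop:boundary} gives positive contractions $e_n\in\Her((a_n-\eps)_+)$ that act as units on $(a_n-3\eps)_+$ and satisfy $e_n-e_n^2\precsim g_n$. Then $e=[(e_n)]$ is a projection in $\Her(a)$, and $\|ea-a\|\le3\eps$. So every hereditary subalgebra has an approximate unit of projections, which characterizes real rank zero \cite[Theorem 2.6]{BP}.
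\end{proof}

\begin{proposition}\label{prop:nineteen}
If $A$ also satisfies \eqref{Q}, then $A$ is locally $19$-generated.
\end{proposition}
\begin{proof}
For $h$ strictly positive, the algebras $\Her((h-\delta)_+)$ have dense union. So we may assume that $A=\Her(d_0)$, where $[d_0]$ is below a multiple of every nonzero class. Fix $d=(d_0-\delta_0)_+\ne0$ with $\delta_0>0$, and $m$ with $[d_0]\le m[d]$. Let $y_1,\dots,y_L\in A_\sa$ and $\eps>0$, and put $\delta=\eps/(2L\sqrt m)$.

\emph{Approximation in traces.} Choose a projection $p\in Q_A$ with $\|py_lp-y_l\|<\delta/3$. Apply Proposition \ref{prop:tracial} in $pQ_Ap$ with tolerance $\delta/3$, taking the approximants to be self-adjoint polynomials in the eight generators. Lift the generators to sequences.

Elements of $J_0$ tend to zero in $\|\cdot\|_{2,T(A)}$. So every limit of tracial states of $A$ along a free ultrafilter defines a positive trace of norm at most one on $Q_A$. Hence, in a late coordinate, $y_l=b_l+r_l$, where $\|r_l\|_{2,T(A)}<\delta$ and the $b_l$ are self-adjoint polynomials in eight self-adjoint elements of $A$.

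\emph{Approximation modulo Cuntz-small elements.} Take $r_l'$ and $z_0$ as in \eqref{eq:truncate}. By \eqref{Q}, a lower semicontinuous $2$-quasitrace with $d_\tau(d)<\infty$ is a bounded trace, of norm $d_\tau(d_0)\le m\,d_\tau(d)$. So $4L\,d_\tau(z_0)\le d_\tau(d)$ for all lower semicontinuous $2$-quasitraces.

Choose a projection $z\in\overline{z_0Q_Az_0}$ with $\|zr_l'z-r_l'\|<\eps$. It is Cuntz below $(z_0-\delta')_+$ for some $\delta'>0$, so (C2) gives $2KL[z]\le K[d]$ for some $K$. Choose a projection $q\ge z$ in $Q_A$ with $\|qd_0q-d_0\|<\delta_0$. Then $d\precsim q$, and Proposition \ref{prop:small} applies to the $zr_l'z$ in $qQ_Aq$.

Choose $h_0\in A_\sa$ with infinite spectrum, and pairwise orthogonal nonzero positive elements $c_1,\dots,c_{2L}\in C^*(h_0)$. Let $g\neq0$ be Cuntz below all $c_i$. By (L), there are self-adjoint polynomials $b_l'$ in eight further self-adjoint elements of $A$, and $t_l\in A_\sa$, with
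\[
\|r_l'-b_l'-t_l\|<2\eps,\qquad|t_l|\precsim g .
\]

\emph{The Cuntz-small elements.} Let $s_1,\dots,s_{2L}$ be the positive and negative parts of the $t_l$. Choose $v_i$ with $\|v_i^*c_i^3v_i-s_i\|<\eps$, and put $x=\sum_ic_iv_i$. Then $x^*c_ix=v_i^*c_i^3v_i$, so each $t_l$ is within $2\eps$ of $C^*(h_0,x)$. In all we have used $8+8+3$ self-adjoint elements, and the error is less than $5\eps$.
\end{proof}

\section{Small perturbations and the generic generator}\label{sec:final}
For real rank zero we join the generators of corners by off-diagonal elements. This is the method of the density theorem in \cite{ELN}, in approximate form.

\begin{lemma}\label{lem:corners}
Let $A$ be unital of real rank zero, and let $1=\sum_ip_i$ be a partition such that each $p_iAp_i$ is locally $2$-generated. Let $a=\sum_i\lambda_ip_i$ with $\lambda_i\in\R$, and let $b\in A_\sa$ satisfy $p_ibp_i\in\R p_i$. For every finite $F\subset A$ and $\eps>0$, there are $a',b'\in A_\sa$, within $\eps$ of $a,b$, with $F\subset_\eps C^*(a',b')$.
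\end{lemma}
\begin{proof}
We may assume that the $\lambda_i$ are distinct and nonzero and that $F=F^*$. Fix $i<j$ and $y\in p_iFp_j$. By (R2), we can perturb $x=p_ibp_j$ so that it has source and range projections $s,r\in A$. Put $x'=x+\eta(p_i-r)y(p_j-s)$ with $\eta>0$ small. The closed ideal generated by $x'$ contains $rx'=x$, hence $r$ and $s$, and hence $y$. So $y$ is a limit of sums of products $cx'd$ with $c\in p_iAp_i$ and $d\in p_jAp_j$.

Each such approximation survives a small further change of $x'$. Treating all $y$ and $i<j$ in turn, we perturb the off-diagonal blocks of $b$, keeping it self-adjoint, so that
\[
F\subset_\eps C^*\Bigl(\bigcup_iF_i\cup\{p_ibp_j:i\ne j\}\Bigr)
\]
for some finite sets $F_i\subset p_iAp_i$. Choose $a_i,b_i\in(p_iAp_i)_\sa$ whose polynomials approximate $F_i$ sufficiently well, and rescale them to have very small norm. Put $a'=a+\sum_ia_i$ and $b'=b+\sum_ib_i$. The $p_i$ are spectral projections of $a'$. So $C^*(a',b')$ contains all $a_i$, $b_i$, and $p_ibp_j$.
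\end{proof}

In the next two lemmas $A$ is as in Section \ref{sec:sr1}, and functional calculus takes place in the minimal unitization $\widetilde A$. Call $a\in A_\sa$ \emph{thin} if, for all $x\in A$, $0\ne g\in A_+$, $\delta>0$, and $\lambda\in\R$, there is a continuous $f:\R\to[0,1]$, equal to $1$ near $\lambda$, with
\begin{equation}\label{eq:thin}
(xf(a)^2x^*-\delta)_+\precsim g .
\end{equation}

\begin{lemma}\label{lem:thin}
The thin elements are dense in $A_\sa$.
\end{lemma}
\begin{proof}
Fix a contraction $x$, a nonzero $g\in A_+$, and $\delta>0$. Let $\mathcal U$ be the set of $a$ such that, for every $\lambda$, \eqref{eq:thin} holds for some such $f$ and some positive constant smaller than $\delta$. Finitely many functions $f$ suffice for $|\lambda|\le\|a\|+1$, and the condition is trivial off the spectrum. So $\mathcal U$ is open by (C1).

It is enough to show that $\mathcal U$ is dense. Indeed, Baire's theorem can then be applied with $x$ in a countable dense subset of the unit ball, $g\in\{g_n\}$, and $\delta$ rational. By (C1), every element of the intersection is thin.

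Let $a\in A_\sa$ and $\eps>0$, and choose $g'\ne0$ with $2[g']\le[g]$. In the hereditary subalgebra of $Q_A$ generated by $a^2+x^*x$, choose a projection $p$ with $\|a-pap\|<\eps/2$ and $\|x-xp\|<\delta/8$. There is $\bar a=\sum_i\lambda_ip_i$ with $\sum_ip_i=p$ and $\|\bar a-a\|<\eps$. Since $A$ is simple, $p$ lies in the closed ideal generated by $g'$, and thus in the one generated by the projections of $\overline{g'Q_Ag'}$. By (R3), we may subdivide so that every $p_i\precsim g'$. We may then take the $\lambda_i$ distinct.

Lift $\bar a$ to self-adjoint $a_n$ with $\|a_n-a\|<\eps$. Suppose that $f$ is nonzero at no more than one $\lambda_i$. Then $pf(\bar a)^2p\precsim g'$, so $\|xf(\bar a)^2x^*-s^*g's\|<\delta/2$ for some $s\in Q_A$. By (L) and (C1), for large $n$,
\[
(xf(a_n)^2x^*-\delta/2)_+\precsim g'\oplus g'\precsim g .
\]
Finitely many such $f$ handle all $|\lambda|\le\|a\|+\eps$. Hence $a_n\in\mathcal U$ for large $n$.
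\end{proof}

Fix a thin element $a$ and a nonzero $g\in A_+$. Call a compact set $\Lambda\subset\R$ \emph{$g$-small} if, for every $x\in A$, $\delta>0$, and neighborhood $U$ of $\Lambda$, there is a continuous $f:\R\to[0,1]$, supported in $U$ and equal to $1$ on $\Lambda$, with
\[
(f(a)x^*xf(a)-\delta)_+\precsim g.
\]
The set $\{0\}$ is $g$-small, by \eqref{eq:thin}, (C1), and the equivalence $(s^*s-\delta)_+\sim(ss^*-\delta)_+$.

For $\lambda\ne0$, apply \eqref{eq:thin} with $x=a$ and $\delta=\lambda^2/2$. It shows that $f(a)\precsim g$ for every $f\geq0$ supported close enough to $\lambda$. So all sufficiently small compact neighborhoods of $\lambda$ are $g$-small. It also shows that $\sigma(a)$ has no nonzero isolated point. Otherwise the corresponding spectral projection would be Cuntz below every nonzero positive element, hence properly infinite, contrary to stable rank one.

\begin{lemma}\label{lem:link}
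Let $\Lambda$ be $g$-small. Let $U$ be a neighborhood of $\Lambda$ such that $gf(a)=0$ for all continuous $f$ supported in $U$. Let $b,h\in A_\sa$ and $\eps>0$. Then there are $f$ supported in $U$ and $t\in\overline{gAf(a)}$, with $\|t\|<\eps$, such that in every unital representation of $\widetilde A$,
\[
\xi=1_\Lambda(a)\xi,\quad g(b+t+t^*)\xi=0\quad\Longrightarrow\quad\|h\xi\|\le\eps\|\xi\| .
\]
\end{lemma}
\begin{proof}
Take $\delta>0$ with $\delta+\sqrt{3\delta}<\eps$. Choose $f$ as in the definition of $g$-smallness, so that $k=f(a)$ and $m=k(b^2+h^2)k$ satisfy $(m-\delta)_+\precsim g$. Let $c=\varphi(m)$, where $\varphi$ is $0$ on $[0,2\delta]$, is $1$ on $[3\delta,\infty)$, and is linear in between. Then
\[
\|bk(1-c)\|\le\sqrt{3\delta},\qquad\|hk(1-c)\|\le\sqrt{3\delta}.
\]
For some $\gamma>0$ we have $(m-\frac32\delta)_+\precsim(g-\gamma)_+$. By (S1) and functional calculus, there is a contraction $v\in A$ with $v^*vc=c$ and $vv^*\in\Her((g-\gamma)_+)$. Choose positive contractions $e_1,e_2,e_3\in C^*(g)$ with $e_1v=v$, $e_2e_1=e_1$, and $e_3e_2=e_2$.

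The element $X=bkv^*+1-e_1$ satisfies $X(1-e_2)=1-e_2$ and $Xvc=bkc$. By stable rank one, $X+s$ is invertible for some arbitrarily small $s\in\widetilde A$. Then $Y=(1+s)^{-1}(X+s)$ is invertible and satisfies $Y(1-e_2)=1-e_2$. We may assume that $\|Y-X\|<\delta$. Put
\[
t=e_3(Yvc-bk)\in\overline{gAk}.
\]
Then $\|t\|\le\delta+\sqrt{3\delta}<\eps$.

Let $\xi$ be as in the statement. Then $k\xi=\xi$, so $g\xi=0$ and $t^*\xi=0$. Therefore $\zeta=Yvc\xi$ satisfies $e_2\zeta=e_2(b+t+t^*)\xi=0$. It follows that $Y\zeta=\zeta$, so $\zeta=vc\xi$ because $Y$ is injective. Since $e_2v=v$, we get $\zeta=e_2\zeta=0$, and then $c\xi=v^*\zeta=0$. Finally, $\|h\xi\|=\|hk(1-c)\xi\|\le\eps\|\xi\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $y\in A$ and $\eps>0$, the set $\{x:\dist(y,C^*(x))<\eps\}$ is open. By separability, the generators form a countable intersection of such sets. By Baire's theorem, it suffices to approximate any $a,b\in A_\sa$ by self-adjoint $a',b'$ with $\dist(y,C^*(a',b'))<\eps$.

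\smallskip
\emph{The real rank zero case.} We first show that every corner $D=pAp$ is locally $2$-generated. Given a finite subset of $D$ and a tolerance, apply Lemma \ref{lem:split} with $n=16$. Then $e=\sum_\alpha e_\alpha$, where $e_\alpha De_\alpha\cong M_{m}(D')$ for some $m\ge16$ and some corner $D'$ of $A$, both depending on $\alpha$. By Corollary \ref{cor:sixteen}, $D'$ is locally $m$-generated.

If $x_1,\dots,x_m\in D'_\sa$ have norm less than $1/2$, then
\[
\operatorname{diag}(1+x_1,\dots,m+x_m)\qquad\text{and}\qquad\sum_{i<m}(e_{i,i+1}+e_{i+1,i})
\]
generate $M_m(C^*(1,x_1,\dots,x_m))$. So each $e_\alpha De_\alpha$ is locally $2$-generated. Lemma \ref{lem:corners}, applied to the pair $(0,0)$, shows that $eDe$ is too. To include $E_0$, take the direct sum of a pair in $eDe$ with a generating pair of $E_0$, after adding a large multiple of $e$ to its first member. Thus $D$ is locally $2$-generated.

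Since $A$ has an approximate unit of projections, we may assume that $a,b,y$ lie in a corner $pAp$. Approximate $a$ by an element with finite spectrum, and refine its spectral partition by (R1) applied to $b$. After a small change of the diagonal blocks of $b$, Lemma \ref{lem:corners} applies and gives $a'$ and $b'$.

\smallskip
\emph{The simple stable rank one case.} Elementary algebras have real rank zero, so assume that $A$ is non-elementary. We may assume that $a\neq0$. Changing its sign if necessary, we may also assume that $\|a\|\in\sigma(a)$, and we take $\eps<\|a\|$. We will move each of $a$ and $b$ by less than $7\eps$.

\emph{Step 1: making $b$ scalar on a spectral region.} Put $\lambda=\|a\|-\eps$. Choose a positive $d_1\in\Her((a-\lambda)_+)$ of norm one and a pure state $\phi$ with $\phi(d_1)=1$. Let $\mu=\phi(b)$. By excision \cite[Proposition 2.2]{AAP}, there is a positive contraction $x$ with $\phi(x)=1$ and $\|xd_1(b-\mu)d_1x\|<\eps$. Then $d=d_1x^2d_1$ has norm one, and $\|d(b-\mu)d\|<\eps$.

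The element $a_1=\min(a,\lambda)+\eps d$ satisfies $(a_1-\lambda)_+=\eps d$. Put $f(t)=\min\{1,2(t-\lambda)_+/\eps\}$ and $O=(\lambda+\eps/2,\infty)$. Then
\[
\|f(a_1)(b-\mu)f(a_1)\|<4\eps,\qquad\sigma(a_1)\cap O\ne\varnothing .
\]
Both conditions are open, so Lemma \ref{lem:thin} gives a thin $a'$ within $\eps$ of $a_1$ that satisfies them. We fix $a'$ from now on. Put $b_1=b-f(a')(b-\mu)f(a')$. If $e$ and $e'$ are functions of $a'$ supported in $O$, then $eb_1e'=\mu ee'$.

\emph{Step 2: making room for nineteen generators.} The set $\sigma(a')\cap O$ is infinite. Choose disjoint compact intervals $O_0,\dots,O_{19},O_*\subset O$ whose interiors meet $\sigma(a')$, and put $K=O_0\cup\dots\cup O_{19}$. Let $g_*$ be a nonzero positive function of $a'$ supported in $O_*$. Let $e_i=f_i(a')$, where $0\le f_i\le1$ is supported in $O_i$ and equals $1$ near a point of $\sigma(a')$.

The hereditary subalgebras $\{x:e_ix=x=xe_i\}$ are nonzero. By (S1), there are a nonzero $g\in A_+$ and $v_1,\dots,v_{19}\in A$ with
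\[
v_i^*v_i=g,\qquad e_iv_i=v_i=v_ie_0 .
\]
Scale them so that $b_2=b_1+\sum_i(v_i+v_i^*)$ is within $\eps$ of $b_1$. Consider the closed affine space
\[
\mathcal B=\{c\in A_\sa:e_ice_j=e_ib_2e_j\text{ for }0\le i,j\le19\}.
\]
Every $c\in\mathcal B$ satisfies $e_ice_0=v_i$ and $e_ice_i=\mu e_i^2$ for $i\geq1$. In particular, $g\in C^*(a',c)$.

\emph{Step 3: making $g$ full.} Cover $\R\setminus K$ by countably many $g$-small sets $\Lambda$ disjoint from $K$, and form the pairs $(\Lambda,g)$. Cover $K$ by finitely many $g_*$-small sets $\Lambda$ disjoint from $O_*$, and form the pairs $(\Lambda,g_*)$. Let $h\in A$ be strictly positive. For each pair $(\Lambda,g')$ and each $n\in\N$, let $Z(\Lambda,g',n)$ be the set of $c\in\mathcal B$ for which some state $\psi$ on $\widetilde A$ satisfies
\[
\psi\bigl(\rho_\Lambda(a')\bigr)=0,\qquad\psi(cg'^2c)=0,\qquad\psi(h^2)\ge1/n,
\]
where $\rho_\Lambda(s)=\dist(s,\Lambda)$.

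This set is closed, by compactness of the state space. It has empty interior by Lemma \ref{lem:link}, used with $U=\R\setminus K$ or $U=\R\setminus O_*$ respectively. The perturbations from that lemma stay in $\mathcal B$, because $te_j=0$ for all $j$ in the first case and $e_it=0$ for all $i$ in the second. By Baire's theorem, some $b_3\in\mathcal B$ within $\eps$ of $b_2$ lies in none of these sets.

Let $B=C^*(a',b_3)$, and let $I$ be the closed ideal of $B$ generated by $g$. We claim that $\overline{AI}=A$. If not, some state of $A$ vanishes on $I$. In its GNS representation the space $H_0=\{\xi:I\xi=0\}$ is nonzero and reduces $B$, and $h$ is injective.

We have $gb_3H_0=0$. So $1_\Lambda(a')H_0=0$ for each pair $(\Lambda,g)$, since a unit vector in this subspace of $H_0$ would put $b_3$ in some $Z(\Lambda,g,n)$. Thus the spectral measure of $a'$ on $H_0$ is concentrated on $K$. It follows that $g_*H_0=0$, and hence $g_*b_3H_0=0$. The same argument with the pairs $(\Lambda,g_*)$ now gives $H_0=0$. This contradiction proves the claim.

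\emph{Step 4: inserting the generators.} By the claim, $IAI$ spans a dense subspace of $A$. So $y$ is within $\eps/2$ of a finite sum $\sum_js_jy_js_j'$ with $s_j,s_j'\in B$ and $y_j\in D=\Her(g)$. The algebra $D$ is locally $19$-generated by Proposition \ref{prop:nineteen}, and $gD_\sa g$ is dense in $D_\sa$. So there are $x_1,\dots,x_{19}\in D_\sa$ such that the $y_j$ are as close as we wish to $C^*(gx_1g,\dots,gx_{19}g)$. For $\eta>0$, put
\[
b'=b_3+\eta\sum_iv_ix_iv_i^* .
\]
Then $e_ib'e_0=v_i$ and $e_ib'e_i=\mu e_i^2+\eta v_ix_iv_i^*$. Hence $C^*(a',b')$ contains every $gx_ig$, whatever the value of $\eta$. As $\eta\to0$, the distances from $s_j$ and $s_j'$ to $C^*(a',b')$ tend to zero. For small $\eta$ we therefore have $\|b'-b\|<7\eps$ and $\dist(y,C^*(a',b'))<\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:comparison}]
Matrix algebras fall under Theorem \ref{thm:main}(1), so let $A$ be infinite-dimensional. We use the implications assembled in \cite[Section 1 and Lemma 2.2]{ELN}. Strict comparison gives \eqref{Q} by \cite[Theorem 3.6]{NR} and pureness by \cite[Corollary B]{Th3}. A separable simple unital pure algebra with a tracial state has stable rank one \cite{L2}. Now apply Theorem \ref{thm:main}(2).
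\end{proof}

\begin{remark}
In \cite{Ma}, comparison is assumed only for elements of $A_+$. With CPoU this implies strict comparison as defined here, so Corollary \ref{cor:comparison} contains that theorem as stated.

To see this, let $A$ be infinite-dimensional, let $a,b\in(A\otimes\mathcal K)_+$ satisfy $d_\tau(a)<d_\tau(b)$ on $T(A)$, and let $\eps>0$. Property (S4) holds in every $C^*$-algebra. Together with compactness of $T(A)$, it gives $a_1,b_1\in M_n(A)_+$, a nonzero $b_0\in A_+$, and $\delta>0$ with
\[
(a-\eps)_+\precsim(a_1-2\delta)_+,\qquad n[b_0]+[b_1]\le[b],\qquad d_\tau(a_1)\le d_\tau((b_1-\delta)_+)\quad(\tau\in T(A)).
\]
Under CPoU, matrix algebras over the uniform tracial ultrapower have real rank zero and comparison of projections by traces \cite[Section 7]{TC}. So $a_1\precsim b_1$ there. Hence $a_1\le s^*b_1s+t+\delta1$ for some $s\in M_n(A)$ and some positive $t\in M_n(A)$ of arbitrarily small uniform trace. Since $t\le n\bigoplus_it_{ii}$, (C1) gives $(a_1-2\delta)_+\precsim b_1\oplus\bigoplus_i(nt_{ii}-\delta)_+$. Comparison in $A_+$ puts each $(nt_{ii}-\delta)_+$ below $b_0$. Thus $(a-\eps)_+\precsim b$.
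\end{remark}

\begin{thebibliography}{AGEP}
\bibitem{AAP}C. A. Akemann, J. Anderson, and G. K. Pedersen. Excising states of $C^*$-algebras. \textit{Canad. J. Math.} \textbf{38} (1986), 1239--1260.

\bibitem{AGEP}T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli, and G. Patchell. Strict comparison in reduced group $C^*$-algebras. \textit{Invent. Math.} \textbf{242} (2025), 639--657.

\bibitem{APRT}R. Antoine, F. Perera, L. Robert, and H. Thiel. $C^*$-algebras of stable rank one and their Cuntz semigroups. \textit{Duke Math. J.} \textbf{171} (2022), 33--99.

\bibitem{AP}P. Ara and E. Pardo. Refinement monoids with weak comparability and applications to regular rings and $C^*$-algebras. \textit{Proc. Amer. Math. Soc.} \textbf{124} (1996), 715--720.

\bibitem{BK}E. Blanchard and E. Kirchberg. Non-simple purely infinite $C^*$-algebras: the Hausdorff case. \textit{J. Funct. Anal.} \textbf{207} (2004), 461--513.

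\bibitem{BCC}B. Bouwen, J. Castillejos, and J. Curda. The generator problem for $C^*$-algebras with comparison. arXiv:2610.13792.

\bibitem{BP}L. G. Brown and G. K. Pedersen. $C^*$-algebras of real rank zero. \textit{J. Funct. Anal.} \textbf{99} (1991), 131--149.

\bibitem{TC}J. R. Carri\'on, J. Castillejos, S. Evington, J. Gabe, C. Schafhauser, A. Tikuisis, and S. White. Tracially complete $C^*$-algebras. arXiv:2310.20594.

\bibitem{CES}A. Ciuperca, G. A. Elliott, and L. Santiago. On inductive limits of type-I $C^*$-algebras with one-dimensional spectrum. \textit{Int. Math. Res. Not.} (2011), 2577--2615.

\bibitem{E}E. G. Effros. \textit{Dimensions and $C^*$-algebras}. CBMS Regional Conference Series in Mathematics 46, 1981.

\bibitem{ELN1}G. A. Elliott, C. G. Li, and Z. Niu. A simple separable $C^*$-algebra which is not singly generated. arXiv:2608.13707.

\bibitem{ELN}G. A. Elliott, C. G. Li, and Z. Niu. On the generators of separable unital $C^*$-algebras. arXiv:2610.17411.

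\bibitem{ELN2}G. A. Elliott, C. G. Li, and Z. Niu. Single generation of transformation group algebras. arXiv:2610.21037.

\bibitem{ERS}G. A. Elliott, L. Robert, and L. Santiago. The cone of lower semicontinuous traces on a $C^*$-algebra. \textit{Amer. J. Math.} \textbf{133} (2011), 969--1005.

\bibitem{EHSS}S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, and S. White. Regular simple nuclear $C^*$-algebras. arXiv:2610.09390.

\bibitem{F}X. Fu. From stable rank one to real rank zero: a note on tracial approximate oscillation zero. arXiv:2512.23911.

\bibitem{FL}X. Fu and H. Lin. Tracial approximation in simple $C^*$-algebras. \textit{Canad. J. Math.} \textbf{74} (2022), 942--1004.

\bibitem{H}U. Haagerup. Quasitraces on exact $C^*$-algebras are traces. \textit{C. R. Math. Acad. Sci. Soc. R. Can.} \textbf{36} (2014), 67--92.

\bibitem{KR}E. Kirchberg and M. R{\o}rdam. Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra. \textit{J. Reine Angew. Math.} \textbf{695} (2014), 175--214.

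\bibitem{LN}C. G. Li and Z. Niu. Stable rank of $C(X)\rtimes\Gamma$. arXiv:2008.03361.

\bibitem{LNR}C. G. Li, Z. Niu, and V. M. Ruzicka. Villadsen algebras are singly generated. arXiv:2604.07688.

\bibitem{L1}H. Lin. Type I $C^*$-algebras of real rank zero. \textit{Proc. Amer. Math. Soc.} \textbf{125} (1997), 2671--2676.

\bibitem{L2}H. Lin. Strict comparison and stable rank one. \textit{J. Funct. Anal.} \textbf{289} (2025).

\bibitem{Ma}X. Ma. A single generation theorem for simple unital $C^*$-algebras with CPoU and comparison. arXiv:2610.28478.

\bibitem{NR}P. W. Ng and L. Robert. Sums of commutators in pure $C^*$-algebras. \textit{M\"unster J. Math.} \textbf{9} (2016), 121--154.

\bibitem{SG}OpenAI. Relative generation and the generator problem for finite factors. Preprint, September 23, 2026, \url{https://github.com/openai/math}.

\bibitem{PR}F. Perera and M. R{\o}rdam. AF-embeddings into $C^*$-algebras of real rank zero. \textit{J. Funct. Anal.} \textbf{217} (2004), 142--170.

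\bibitem{P}S. Popa. Independence properties in subalgebras of ultraproduct $\mathrm{II}_1$ factors. \textit{J. Funct. Anal.} \textbf{266} (2014), 5818--5846.

\bibitem{R1}L. Robert. The cone of functionals on the Cuntz semigroup. \textit{Math. Scand.} \textbf{113} (2013), 161--186.

\bibitem{R2}L. Robert. Selfless $C^*$-algebras. \textit{Adv. Math.} \textbf{478} (2025), 110409.

\bibitem{Ro}M. R{\o}rdam. On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II. \textit{J. Funct. Anal.} \textbf{107} (1992), 255--269.

\bibitem{RW}M. R{\o}rdam and W. Winter. The Jiang--Su algebra revisited. \textit{J. Reine Angew. Math.} \textbf{642} (2010), 129--155.

\bibitem{Th1}H. Thiel. Generators in $\mathcal Z$-stable $C^*$-algebras of real rank zero. \textit{J. Noncommut. Geom.} \textbf{16} (2022), 1259--1281.

\bibitem{Th2}H. Thiel. The generator rank of subhomogeneous $C^*$-algebras. \textit{Canad. J. Math.} \textbf{75} (2023).

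\bibitem{Th3}H. Thiel. Ranks of operators and pureness of $C^*$-algebras. arXiv:2610.06761.

\bibitem{TW}H. Thiel and W. Winter. The generator problem for $\mathcal Z$-stable $C^*$-algebras. \textit{Trans. Amer. Math. Soc.} \textbf{366} (2014), 2327--2343.

\bibitem{V}A. Vaccaro. Stable rank one, tracial local homogeneity and uniform property $\Gamma$. arXiv:2604.24682.

\bibitem{Z}S. Zhang. A Riesz decomposition property and ideal structure of multiplier algebras. \textit{J. Operator Theory} \textbf{24} (1990), 209--225.
\end{thebibliography}
\end{document}
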